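\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}

\title{Lossless mean value estimates in ellipsephic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vinogradov's mean value theorem, missing digits, $\Lambda(p)$ sets, entropy}

\begin{document}

\begin{abstract}
We study Vinogradov systems whose variables carry arbitrary weights and have their digits, in an odd prime base, confined to a fixed set. For every digit set and every degree we locate the critical exponent. Below it, the mean value is at most a constant multiple of the diagonal contribution, with no factor $X^{\epsilon}$. From the critical exponent onwards, we determine the exact power of $X$.
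\end{abstract}
\maketitle

\section{Introduction}
For $k\geq 2$, the Vinogradov system
\begin{equation}\label{system}
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\quad(1\leq j\leq k)
\end{equation}
has at least $(\#\cS)^s$ solutions with variables in a finite set $\cS$. We ask when this is the true order of magnitude, up to a constant, for sets of integers with restricted digits.

Fix an odd prime $p$ and a set $A\subset\{0,\dots,p-1\}$ of $r\geq2$ digits. Let $\cE$ be the \emph{ellipsephic} set consisting of $0$ and the natural numbers whose base $p$ digits all lie in $A$. Put $\cE(X)=\cE\cap[0,X)$ and $Y=\#\cE(X)$, so that $Y\asymp X^d$ with $d=\log r/\log p$. We also write
\[
\Delta=2+3+\dots+k,
\]
so that $\Delta=2$ in the quadratic case.

\begin{theorem}\label{basicthm}
Suppose that $r<p$, and let $s\leq 1+\Delta/d$ be a natural number. For every finite set $\cS\subset\cE$, the system \eqref{system} has $O\big((\#\cS)^s\big)$ solutions in $\cS$. In particular, the number of solutions in $\cE(X)$ is $\asymp Y^s$.
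\end{theorem}

Here and below, implied constants may depend on $p$, $A$, $k$, $s$ and $\epsilon$. For unrestricted variables the critical value of $s$ is $k(k+1)/2$, by the work of Wooley \cite{W3,NEC} and of Bourgain, Demeter and Guth \cite{BDG}, whose bounds contain a factor $X^\epsilon$. When $k=2$, Deng, Fan, Guo, Guo and Luo \cite{DFGGL} recently removed this factor for $s<3$, with arbitrary weights. At $s=3$ the loss is exactly one logarithm; see \cite{DFGGL} and Li and Yung \cite{LY}. By Theorem \ref{basicthm}, the logarithm disappears once a single digit is forbidden.

Our main result allows weights and real exponents. For $s\geq1$, let
\[
\fJ_{s,k}(X)=\sup\oint\Big|\sum_{x\in\cE(X)}\fa_x e(\alpha_1x+\dots+\alpha_kx^k)\Big|^{2s}\,d\bm\alpha,
\]
where $e(z)=e^{2\pi iz}$, the integral is over $\TT^k=(\mathbb R/\ZZ)^k$, and the supremum is over complex weights with $\sum|\fa_x|^2=1$. The additive structure of the digits is measured by the linear problem, through the exponent
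\begin{equation}\label{theta}
\theta(s)=\lim_{X\to\infty}\frac{\log\fJ_{s,1}(X)}{\log X}.
\end{equation}
We check in Lemma \ref{linear} that $\theta$ is well defined and convex, that $\theta(1)=0$, and that
\begin{equation}\label{thetabds}
\max\{0,sd-1\}\leq\theta(s)\leq\theta(t)+(s-t)d\qquad(1\leq t\leq s).
\end{equation}
There is therefore a unique number $s^*$ with $\theta(s^*)=\Delta$, and $s^*\geq3$.

\begin{theorem}\label{mainthm}
Let $k\geq2$ and $2\leq r\leq p$.
\begin{enumerate}
\item[(i)] If $1\leq s<s^*$, then $\fJ_{s,k}(X)\ll1$.
\item[(ii)] If $s\geq s^*$, then $X^{\theta(s)-\Delta}\ll\fJ_{s,k}(X)\ll X^{\theta(s)-\Delta+\epsilon}$.
\end{enumerate}
\end{theorem}

Thus $\{(x,\dots,x^k):x\in\cE\}$ is a $\Lambda(2s)$ set for every $s<s^*$ and for no $s>s^*$. Part (i) is the main point of the paper. We have not removed the factor $X^\epsilon$ in part (ii), and in particular we do not decide whether $\fJ_{s^*,k}(X)$ is bounded when $r<p$.

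To compute with $\theta$, for a set of integers $\cS\subset[0,M)$ we let
\[
\kappa_s(\cS,M)=\max\bigg\{\frac1M\sum_{u=1}^{M}\Big|\sum_{x\in\cS}\fa_xe(ux/M)\Big|^{2s}:\ \sum_{x\in\cS}|\fa_x|^2=1\bigg\}.
\]
Lemma \ref{linear} shows that $p^{\theta(s)}\leq\kappa_s(A,p)$.

\begin{corollary}\label{range}
If $r<p$, then $1+\Delta/d<s^*\leq(1+\Delta)/d$. Hence Theorem \ref{basicthm} holds.
\end{corollary}
\begin{proof}
The squared modulus of the sum defining $\kappa_s(A,p)$ has mean $1$ and never exceeds $r$, so $\kappa_s(A,p)\leq r^{s-1}$. For $s>1$, equality would force it to take only the values $0$ and $r$, and then $r$ would divide $p$. Thus $\theta(s)<(s-1)d$. The upper bound for $s^*$ comes from \eqref{thetabds}. For Theorem \ref{basicthm}, take equal weights on $\cS$.
\end{proof}

These mean values were first studied by Biggs \cite{Bq,Bg}. Suppose that, for some integer $t\geq2$, every residue modulo $p$ has at most $p^\delta$ representations as an ordered sum of $t$ elements of $A$. Her quadratic theorem \cite[Theorem 1.2]{Bq} gives
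\begin{equation}\label{biggs}
\fJ_{s,2}(X)\ll Y^{s-3t}X^{3\delta+\epsilon}\qquad(s\geq3t).
\end{equation}
(She counts representations of integers and allows an implied constant, which alters $\delta$ by $O_t(1/\log p)$.) Chang, de Dios Pont, Greenfeld, Jamneshan, Li and Madrid \cite{Cetal} obtained, in our notation, $\fJ_{3t,2}(X)\ll X^{3\theta(t)+\epsilon}$. Both bounds lose a power of $X$. More recently, Demeter and Fu \cite{DF} saved a power over the generic bound $\fJ_{s,2}(X)\ll Y^{s-3+\epsilon}$ for all $s>3$ and all proper digit sets. They also conjectured a decoupling inequality for Ahlfors--David regular sets which would give $\fJ_{s,2}(X)\ll X^\epsilon$ at $s=1+2/d$. In odd prime bases, Corollary \ref{range} establishes this consequence without the $X^\epsilon$. Under the hypothesis of Biggs, we have the following.

\begin{corollary}\label{biggscor}
With $t$ and $\delta$ as above, let $s\geq t$. If $s<t+(\Delta-\delta)/d$, then $\fJ_{s,k}(X)\ll1$. Otherwise $\fJ_{s,k}(X)\ll Y^{s-t}X^{\delta-\Delta+\epsilon}$.
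\end{corollary}
\begin{proof}
Orthogonality and Cauchy's inequality give $\kappa_t(A,p)\leq p^\delta$. By \eqref{thetabds}, it follows that $\theta(s)\leq\delta+(s-t)d$.
\end{proof}

Since $r^t\leq p^{1+\delta}$, this contains \eqref{biggs}. For an explicit example, let $A=\{0,1\}$ and let $s<p$ be a natural number. Then
\[
\kappa_s(A,p)=\max_{0\leq a\leq1}\int_0^1(1+a\cos2\pi\alpha)^s\,d\alpha=2^{-s}\binom{2s}{s},
\]
and equal weights show that this is the value of $p^{\theta(s)}$. In base $11$, therefore, $\fJ_{9,2}(X)$ is bounded, while $\fJ_{10,2}(X)$ grows like a power of $X$.

The proof uses entropy in place of efficient congruencing. We regard the integrand as the density of a random point $\bm\alpha$, and examine this point one block of $p$-adic scales at a time. If many residue classes contribute at once, then in a typical block either the linear coefficient is equidistributed, and there is no constructive interference, or all the other coefficients are essentially determined, which costs measure. This gives part (ii). For part (i) we arrange the support of the weights in a tree. Where the tree branches heavily, a refinement of part (ii) gives a strict saving. Where it branches lightly, the same dichotomy gives a square function estimate that does not depend on the moduli involved.

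Several ingredients are adapted from earlier work. The dichotomy is modelled on the high entropy argument of Einsiedler and Katok \cite{EK}. It is close in spirit to Hochman's inverse theorem \cite{H} and to the projection theorems of Orponen \cite{O} and Wu \cite{Wu}. We use the broad--narrow decomposition of Bourgain and Guth \cite{BG}, and Lemma \ref{refined} is patterned on refined decoupling \cite{GIOW}. Lemma \ref{highlow} is a form of the orthogonality behind the high--low method, as used in \cite{DFGGL,LY}. The only results we quote are classical: the Marcinkiewicz--Zygmund inequality, complex interpolation, basic properties of entropy, and the martingale inequalities of Doob and Burkholder.

Section \ref{prelim} contains the preliminary lemmas. Parts (ii) and (i) of Theorem \ref{mainthm} are proved in Sections \ref{pfii} and \ref{pfi} respectively.

\section{Preliminaries}\label{prelim}
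We begin with the linear problem. Write $\kappa_s(n)=\kappa_s(\cE(p^n),p^n)$.

\begin{lemma}\label{linear}
The limit \eqref{theta} exists. It is convex in $s$, vanishes at $s=1$, and satisfies \eqref{thetabds}. Moreover,
\[
\kappa_s(n)=p^{n\theta(s)+o(n)},\qquad p^{\theta(s)}\leq\kappa_s(A,p),\qquad \fJ_{s,k}(X)\gg X^{\theta(s)-\Delta}.
\]
\end{lemma}
\begin{proof}
If $\cS_i\subset[0,M_i)$, then
\begin{equation}\label{submult}
\kappa_s(\cS_1+M_1\cS_2,M_1M_2)\leq\kappa_s(\cS_1,M_1)\kappa_s(\cS_2,M_2).
\end{equation}
Indeed, the relevant sum has the shape $\sum_{x\in\cS_1}e(ux/M_1M_2)F_x(u/M_2)$. Averaging its $2s$-th power over $u$ in a fixed class modulo $M_2$ gives at most $\kappa_s(\cS_1,M_1)(\sum_x|F_x(u/M_2)|^2)^s$, and Minkowski's inequality yields \eqref{submult}.

Since $\cE(p^{m+n})\subset\cE(p^m)+p^m\cE(p^n)$, Fekete's lemma provides a number $\theta(s)$ with $p^{n\theta(s)}\leq\kappa_s(n)\leq p^{n\theta(s)+o(n)}$. The Marcinkiewicz--Zygmund inequality \cite[Chapter X, \S7]{Z} states that $M^{-1}\sum_{u}|F(u/M)|^{2s}\ll\int_0^1|F|^{2s}$ whenever $F$ has frequencies in $[0,M)$. Thus $\kappa_s(n)\ll\fJ_{s,1}(p^n)$, and averaging over translates gives $\fJ_{s,1}(p^n)\leq\kappa_s(n)$. This proves \eqref{theta}. Sorting the elements of $\cE(p^n)$ by their number of digits, we also deduce from \eqref{submult} that $\kappa_s(n)\leq(n+1)^{2s}\kappa_s(A,p)^n$.

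Convexity follows from H\"older's inequality, and $\theta(1)=0$ from orthogonality. For \eqref{thetabds}, note that the sum defining $\fJ_{s,1}(X)$ is at most $Y^{1/2}$, and that with equal weights it is $\gg Y^{1/2}$ for $|\alpha_1|\leq 1/(10X)$.

Finally, take weights which are extremal for $\fJ_{s,1}(X)$. If $|\alpha_i|\leq X^{-i}/(20k)$ for $2\leq i\leq k$, then multiplication by $e(\alpha_2x^2+\dots+\alpha_kx^k)$ moves the weights by at most $1/2$ in $\ell^2$. The integral over $\alpha_1$ is then at least $2^{-2s}\fJ_{s,1}(X)$, and the last assertion follows.
\end{proof}

From now on, $f(\bm\alpha)$ denotes a finite sum $\sum_{x\in\cE}\fa_xe(\alpha_1x+\dots+\alpha_kx^k)$. A \emph{class of level $j$} is a residue class modulo $p^j$. We write $f_\tau$ for the part of $f$ with $x\in\tau$, and say that $f$ is \emph{supported} on a family of classes if its weights vanish outside their union. As $f_\tau$ is an average of translates of $f$ with unimodular coefficients, we have $\|f_\tau\|_{2s}\leq\|f\|_{2s}$. For a class $\tau$, put
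\[
g_{\tau,a}=\sum_{\rho\text{ of level }a}|f_{\tau\cap\rho}|^2,\qquad g_a=g_{\ZZ,a}.
\]

For $\xi\in\ZZ$, write $\sum_i\alpha_ix^i=c_0+\sum_{i\geq1}c_i(x-\xi)^i$. Then $(c_1,\dots,c_k)$ is a system of coordinates on $\TT^k$, which we call the \emph{coordinates at $\xi$}. For integers $a,j\geq0$, we define the finite subgroups
\begin{align*}
B_{a,j}(\xi)&=\{\bm\alpha: p^{a+(i-1)j}c_i=0\text{ for }1\leq i\leq k\},\\
V_{a,j}(\xi)&=\{\bm\alpha\in B_{a,j}(\xi):c_1=0\},\\
H_a&=\{(u/p^a,0,\dots,0):u\in\ZZ\}.
\end{align*}
Thus $B_{a,j}(\xi)=H_a\oplus V_{a,j}(\xi)$. By the binomial theorem, $B_{a,j}(\xi)$ depends only on $\xi$ modulo $p^j$.

\begin{lemma}\label{gfacts}
Let $\tau$ be a class of level at least $j$, and let $\xi\in\tau$. Then $g_{\tau,a}$ is invariant under $B_{a,j}(\xi)$. On each coset of $H_{a+R}$, the mean of $g_{\tau,a}$ is $g_{\tau,a+R}$, and the mean of $g_{\tau,a}^s$ is at most $\kappa_s(R)g_{\tau,a+R}^s$.
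\end{lemma}
\begin{proof}
If $x,x'\in\tau\cap\rho$, then $p^{a+(i-1)j}$ divides $(x-x')^i$. Using the coordinates at $x'$, we obtain the invariance. The formula for the mean is orthogonality. On a coset of $H_{a+R}$, the function $|f_{\tau\cap\rho}|$ is the modulus of a sum of the kind defining $\kappa_s(R)$, whose weights are the values of $f_{\tau\cap\rho'}$ for the classes $\rho'\subset\rho$ of level $a+R$. The last claim follows on summing over $\rho$ with Minkowski's inequality.
\end{proof}

We now introduce entropy. Let $Z$ be a random point of $\TT^k$ with bounded density $\varphi$. For a finite subgroup $\Gamma$, let $\varphi_\Gamma$ be the mean of $\varphi$ over the cosets of $\Gamma$, and put
\[
\sD^*=\EE\log\varphi,\qquad \sD(\Gamma)=\EE\log(\varphi/\varphi_\Gamma)=\log\#\Gamma-\sH(Z\mid Z+\Gamma).
\]
Here $\sH$ is Shannon entropy, and functions inside expectations are evaluated at $Z$. For $\Gamma\subset\Gamma'$, the chain rule reads
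\begin{equation}\label{chain}
\sD(\Gamma')-\sD(\Gamma)=\log[\Gamma':\Gamma]-\sH(Z+\Gamma\mid Z+\Gamma')\geq0.
\end{equation}
If $F\geq0$ is $\Gamma$-invariant, then Jensen's inequality applied to $F/\varphi_\Gamma$ gives
\begin{equation}\label{gibbs}
\EE\log F\leq\log\oint F+\sD^*-\sD(\Gamma).
\end{equation}

Fix integers $L\geq1$ and $R>k^2L$, and put $Q=p^R$ and $\sigma=1+k^3L\log p$. Given $\xi$ and $j$, we form the chain $B_0\subset C_0\subset B_1\subset C_1\subset\cdots$, where
\[
B_w=B_{wR,j}(\xi),\qquad C_w=B_w+H_{(w+1)R}.
\]
The indices are alternately $Q$ and $Q^{k-1}$. We define two random variables. Let $\log Q-u_w$ be the entropy of the law of $Z+B_w$ given the value of $Z+C_w$, and let $v_w$ be the entropy of the law of $Z+C_w$ given the value of $Z+B_{w+1}$. If $h\geq0$ is $B_w$-invariant and has mean at most $\kappa$ on each coset of $H_{(w+1)R}$, then Jensen's inequality gives, as before,
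\begin{equation}\label{localgibbs}
\EE(\log h\mid Z+C_w)\leq u_w+\log\kappa.
\end{equation}

Let $\mathcal R_w$ be the event that $v_w\leq\sigma$. It depends only on $Z+B_{w+1}$, and it says that the non-linear coefficients are essentially determined in the $w$-th block of scales. The failure of the dichotomy described in the introduction is measured by
\[
E_w(\xi,j)=\EE\big(u_w\bm1_{\{v_{w+1}>\sigma\}}\big),
\]
which depends only on $\xi$ modulo $p^j$. To bound it, for a finite subgroup $V$ on which the first coordinate at $\xi$ vanishes we put
\[
\phi_w(V)=\sD(H_{(w+2)R}+V)-\sD(H_{wR}+V).
\]
By \eqref{chain}, this is $2\log Q$ minus the conditional entropy of $p^{wR}c_1$, given $p^{(w+2)R}c_1$ and given $(c_2,\dots,c_k)$ modulo $V$. It is therefore non-negative, and it decreases as $V$ grows. Let
\[
\sI_w(\xi,j)=\phi_w\big(V_{wR,j}(\xi)\big)-\phi_w\big(V_{(w+2)R,j}(\xi)\big).
\]

\begin{lemma}\label{local}
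If $\xi_1,\dots,\xi_k$ are congruent modulo $p^j$ and distinct modulo $p^{j+L}$, then
\[
E_w(\xi_1,j)\ll_R\sum_{l=1}^k\sI_w(\xi_l,j).
\]
\end{lemma}
\begin{proof}
Condition on the coset $Z+B_{w+2}$, and choose an origin in it. In the coordinates at $\xi_1$, its points have $c_i=t_ip^{-(w+2)R-(i-1)j}$ with $t_i\in\ZZ$. The coset $Z+B_w$ is described by the residues modulo $Q^2$ of $y=t_1$ and $\bm t=(t_2,\dots,t_k)$. Let $\nu(y,\bm t)$ be their joint law, and let $\bar\nu$ be its average over translations of $y$ by multiples of $Q$. Then $v_{w+1}$ is the entropy of $\bm t$ modulo $Q$, and the conditional mean of $u_w$ is $\sum\nu\log(\nu/\bar\nu)$.

Write $\xi_l=\xi_1+p^j\delta_l$. The first coordinate at $\xi_l$ is described by
\[
y_l=y+\Phi_l(\bm t),\qquad\text{where}\quad\Phi_l(\bm t)=\sum_{i=2}^ki\delta_l^{i-1}t_i.
\]
The group $H_{(w+2)R}+V_{wR,j}(\xi_l)$ does not depend on $l$, and its cosets are described by $\bm t$. Hence $\sI_w(\xi_l,j)$ is the mean, over the cosets of $B_{w+2}$, of the mutual information $\sH(y_l)-\sH(y_l\mid\bm t)$. Let $I$ be the sum of these $k$ mutual informations on our chosen coset. It suffices to show that $\sum\nu\log(\nu/\bar\nu)\ll_RI$ whenever $v_{w+1}>\sigma$.

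In that case $\bm t$ modulo $p^{R-k^2L}$ has entropy greater than $1$. So $\bm t$ takes two values $\bm t',\bm t''$, each with probability $\gg_R1$, which are distinct modulo $p^{R-k^2L}$. The determinant of $\Phi_2,\dots,\Phi_k$ is $\pm k!\prod_{l<l'}(\delta_l-\delta_{l'})$, whose $p$-adic valuation is at most $k^2L$. There is therefore an index $l_0$ for which $z=\Phi_{l_0}(\bm t'-\bm t'')$ is not divisible by $Q$.

Let $\chi_l$ and $\psi$ be the square roots of the laws of $y_l$ and $\bm t$. Relative entropy dominates the squared $\ell^2$ distance between square roots, so
\begin{equation}\label{hell}
\sum_{y,\bm t}\Big(\sqrt{\nu(y,\bm t)}-\psi(\bm t)\chi_l\big(y+\Phi_l(\bm t)\big)\Big)^2\leq I\qquad(1\leq l\leq k).
\end{equation}
Compare $l=1$, for which $\Phi_1=0$, with $l=l_0$. We find that $\chi_1$ lies within $O_R(\sqrt I)$, in $\ell^2$, of the translates of $\chi_{l_0}$ by both $\Phi_{l_0}(\bm t')$ and $\Phi_{l_0}(\bm t'')$. Translation by $z$ therefore moves $\chi_1$ by $O_R(\sqrt I)$. Every multiple of $Q$ is a multiple of $z$ modulo $Q^2$, so the same holds for translation by any multiple of $Q$. By \eqref{hell} with $l=1$, these translations of $y$ also move $\sqrt\nu$ by $O_R(\sqrt I)$. At each point, $\sqrt{\bar\nu}$ lies between the least and the greatest of the translates of $\sqrt\nu$. Since $\nu\leq Q\bar\nu$, we conclude that
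\[
\sum\nu\log(\nu/\bar\nu)\leq\sum(\nu-\bar\nu)^2/\bar\nu\leq4Q\sum\big(\sqrt\nu-\sqrt{\bar\nu}\big)^2\ll_RI.\qedhere
\]
\end{proof}

The quantities $\sI_w(\xi,j)$ telescope in $j$, so they are usually small when many values of $j$ are available. A \emph{branching family of height $0$} is a single class. A \emph{branching family of height $\ell+1$} is a union of $k$ branching families of height $\ell$ which, for some $j$, lie in $k$ different classes of level $j+L$ inside one class of level $j$. In this way each member of a family of height $\ell$ acquires branching levels $j_1<\dots<j_\ell$, all smaller than its own level.

\begin{lemma}\label{dichotomy}
Let $\Xi$ be a branching family of height $\ell\geq1$, and let $W\geq1$. There are $\tau\in\Xi$, $\xi\in\tau$, and $j$ at most the level of $\tau$, such that
\[
\sum_{0\leq w<W}E_w(\xi,j)\ll_R\ell^{-1}\sD(H_{(W+1)R}).
\]
\end{lemma}
\begin{proof}
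Pick $\xi_\tau\in\tau$ for each $\tau\in\Xi$. At each branching, apply Lemma \ref{local} to one member from each of the $k$ parts, and average over these choices. This gives
\[
\sum_{\tau\in\Xi}\sum_{i=1}^\ell E_w(\xi_\tau,j_i(\tau))\ll_R\sum_{\tau\in\Xi}\sum_{i=1}^\ell\sI_w(\xi_\tau,j_i(\tau)).
\]
We have $V_{(w+2)R,j}(\xi)\subset V_{wR,j'}(\xi)$ when $j'\geq j+2R$. Splitting the indices $i$ into progressions modulo $2R$, and using the monotonicity of $\phi_w$, we see that the inner sum on the right is at most $2R\phi_w(\{0\})$. Finally, $\sum_{w<W}\phi_w(\{0\})\leq2\sD(H_{(W+1)R})$, and the lemma follows by pigeonholing.
\end{proof}

The next lemma supplies branching families. By a \emph{tree} we mean a finite rooted tree of classes in which the children of each vertex are disjoint proper subclasses of it.

\begin{lemma}\label{broad}
Let $f$ be supported on the leaves of a tree of depth at most $J$, in which each vertex has at most $K$ children. Suppose either that the vertices of depth $i$ have level $iL$, or that $k=2$ and $L=1$. Let $\ell\geq1$. At each point of $\TT^k$, either
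\[
|f|\leq2(k-1)^J(KJ+1)^\ell|f_\tau|
\]
for some leaf $\tau$, or $|f|\leq2K^J\min_{\tau\in\Xi}|f_\tau|$ for some branching family $\Xi$ of leaves, of height $\ell$.
\end{lemma}
\begin{proof}
Under either hypothesis, $k$ families of height $\ell$ lying below different children of one vertex form a family of height $\ell+1$. Let $n(J,\ell)$ be the largest possible size of a set of leaves containing no family of height $\ell+1$. Then $n(J,-1)=0$ and
\[
n(J,\ell)\leq(k-1)n(J-1,\ell)+Kn(J-1,\ell-1),
\]
so $n(J,\ell)\leq(k-1)^J(KJ+1)^\ell$ by induction. The leaves with $|f_\tau|\geq|f|/(2K^J)$ contribute at least $|f|/2$ to $\sum|f_\tau|$. Either they contain a family of height $\ell$, or there are at most $n(J,\ell-1)$ of them.
\end{proof}

We shall use the following inequalities of Burkholder \cite{Bu}. In $L^m$ with $1<m<\infty$, the norm of a sum of martingale differences is comparable with that of their square function. In particular, omitting some of the differences is a bounded operation. Call a class \emph{adjacent} to an integer $z$ if it is maximal among the classes not containing $z$.

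\begin{lemma}\label{highlow}
Let $s\geq2$, and define $q>1$ by $1/q=1-1/(2s-2)$. Let $f$ be supported on a finite family of disjoint classes $\omega$, and put $S=\sum_\omega|f_\omega|^2$. Then
\begin{equation}\label{Sbound}
\|S\|_s\ll\|f\|_2^2+\Big(\sum_\omega\|f_\omega\|_{2s}^{2q}\Big)^{1/q}.
\end{equation}
If, for some integer $z$, every $\omega$ contains $z$ or is adjacent to $z$, then also $\|f\|_{2s}^2\ll\|S\|_s$.
\end{lemma}
\begin{proof}
For $\omega=\xi+p^j\ZZ$, let $P_\omega$ be the Fourier projection onto the frequencies $\bm n\in\ZZ^k$ with
\[
n_1\neq0,\qquad\operatorname{ord}_p(n_2-2\xi n_1)\geq\operatorname{ord}_p(n_1)+j.
\]
As $p$ is odd, disjoint classes give disjoint sets of frequencies. Also $P_\omega|f_\omega|^2=|f_\omega|^2-\|f_\omega\|_2^2$. Let $P_{a,b}$ be the conditional expectation which retains the frequencies with $p^a\mid n_1$ and $p^b\mid n_2-2\xi n_1$. Then
\[
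P_\omega=\sum_{a\geq0}(P_{a,a+j}-P_{a+1,a+j}),
\]
which selects alternate differences from a reverse martingale. So the $P_\omega$ are uniformly bounded on $L^{2s}$. The map $(F_\omega)\mapsto\sum P_\omega F_\omega$ is thus bounded from $\ell^1(L^{2s})$ to $L^{2s}$, and from $\ell^2(L^2)$ to $L^2$. By interpolation it is bounded from $\ell^q(L^s)$ to $L^s$. Taking $F_\omega=|f_\omega|^2$ gives \eqref{Sbound}.

For the last assertion we may discard the class containing $z$, if there is one. Let $f^{(j)}$ be the part of $f$ with $\operatorname{ord}_p(x-z)=j$. The functions $e(-z\alpha_1)f^{(j)}$ are reverse martingale differences with respect to averaging over the groups $H_a$. Each $f^{(j)}$ is a sum of fewer than $p$ of the $f_\omega$, so $\sum_j|f^{(j)}|^2\leq pS$, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{mainthm}(ii)}\label{pfii}
The lower bound is contained in Lemma \ref{linear}. The upper bound follows from the next lemma, on taking $s'=s$ and $p^{n-1}<X\leq p^n$, so that each $f_\omega$ has at most one term. The case $s'>s$ is needed in Section \ref{pfi}.

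\begin{lemma}\label{refined}
Let $1\leq s\leq s'$, and put $\lambda_0=\max\{0,\theta(s')-\Delta\}$. Then
\[
\oint|f|^{2s'}g_n^{s-s'}\,d\bm\alpha\ll_{s'}p^{(\lambda_0+\epsilon)n}\bigg(\sum_{\omega\text{ of level }n}\|f_\omega\|_{2s}^2\bigg)^s,
\]
where the integrand is taken to be zero when $g_n=0$.
\end{lemma}
\begin{proof}
Normalise $f$ so that the sum on the right is $1$, and let $\cM(n)$ be the supremum of the integral. Since $|f|^2\leq p^ng_n$, the number
\[
\lambda=\limsup_{n\to\infty}n^{-1}\log_p\cM(n)
\]
is finite. Suppose that $\lambda>\lambda_0$, and put
\[
\epsilon=(\lambda-\lambda_0)/4,\qquad c=\exp(-k^3/\epsilon),\qquad\eta=c\epsilon/4.
\]
We fix four further parameters, in the following order. Choose $L$ with $k^{2s'}\leq p^{\lambda L/2}$. Choose $R>k^2L$ with $\kappa_{s'}(R)\leq Q^{\theta(s')+\epsilon}$ and $k\sigma\leq\epsilon\log Q$. Let $\ell$ be large in terms of $R$ and $\eta$. Finally, choose $J$ with $2(k-1)^J(p^LJ+1)^\ell\leq k^J$. In the rest of the proof, constants may depend on these parameters, and $n$ is large.

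For a class $\tau$ of level at most $n$, let $F_\tau=(|f_\tau|^{2s'}g_{\tau,n}^{s-s'})^{1/s}$. If $x=\xi+p^mz\in\cE$ with $0\leq\xi<p^m$, then $z\in\cE$. This substitution induces a surjective, and hence measure-preserving, endomorphism of $\TT^k$. Consequently
\begin{equation}\label{rescale}
\sum_{\rho\text{ of level }m}\|F_\rho\|_s\leq\cM(n-m)^{1/s}\qquad(0\leq m\leq n).
\end{equation}
Apply Lemma \ref{broad} to the tree of all classes of levels $0,L,\dots,JL$. As $g_{\tau,n}\leq g_n$, we obtain
\begin{equation}\label{recursion}
\oint F_\ZZ^s\leq p^{\lambda JL/2}\cM(n-JL)+O\big(\max_\Xi\mathcal I_\Xi\big),\qquad\mathcal I_\Xi=\oint\min_{\tau\in\Xi}F_\tau^s,
\end{equation}
where $\Xi$ runs over the branching families of height $\ell$ made of classes of level $JL$. We shall prove that $\mathcal I_\Xi\ll p^{(\lambda-\eta)n}$. Iterating \eqref{recursion} then gives $\lambda\leq\max\{\lambda/2,\lambda-\eta\}$, which is a contradiction.

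Fix $\Xi$ with $\mathcal I_\Xi>0$, and let $Z$ have density $\mathcal I_\Xi^{-1}\min_\tau F_\tau^s$. Put $W=\lfloor n/R\rfloor$, and take $\tau$, $\xi$ and $j\leq JL$ from Lemma \ref{dichotomy}. Since $\sD(H_a)\leq a\log p$ and $\ell$ is large, we have
\begin{equation}\label{errors}
s'\sum_{w<W}E_w(\xi,j)\leq\eta n\log p.
\end{equation}
Put $\pi_w=\PP(\mathcal R_w)$ and $\Pi(x)=\int_0^x\pi_{\lfloor y\rfloor}\,dy$. As $0\leq\Pi(x)\leq x$, a change of variable gives
\[
\int_{cW}^W\big(i\Pi(x)-\Pi(ix)\big)\frac{dx}{x^2}\leq i\int_{cW}^{icW}\Pi(x)\frac{dx}{x^2}\leq i\log i.
\]
The sum of these bounds over $2\leq i\leq k$ is at most $k^3=\epsilon\log(1/c)$. There is therefore an integer $M\in[cW,W]$ with
\begin{equation}\label{goodM}
\Delta\Pi(M)-\sum_{i=2}^k\Pi(iM)\leq\epsilon M+O(1).
\end{equation}

Let $m=MR$, and let $\rho$ run over the subclasses of $\tau$ of level $m$. Put $h_w=g_{\tau,wR}/g_{\tau,(w+1)R}$, with $h_w=1$ where the denominator vanishes. By H\"older's inequality, $g_{\tau,m}^{s'}g_{\tau,n}^{s-s'}\leq(\sum_\rho F_\rho)^s$. Since $\log\mathcal I_\Xi\leq\EE\log F_\tau^s-\sD^*$, it follows that
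\begin{equation}\label{split}
\log\mathcal I_\Xi\leq s'\sum_{w<M}\EE\log h_w+s\,\EE\log\sum_\rho F_\rho-\sD^*.
\end{equation}

Consider the first sum. By Lemma \ref{gfacts}, we may apply \eqref{localgibbs} to $h_w^{s'}$ with $\kappa=\kappa_{s'}(R)$, or to $h_w$ with $\kappa=1$. We do the former on $\mathcal R_{w+1}$ and the latter on its complement. In view of \eqref{errors}, this yields
\begin{equation}\label{gain}
s'\sum_{w<M}\EE\log h_w\leq\sum_{w<M}\EE u_w+(\theta(s')+\epsilon)\Pi(M)\log Q+\eta n\log p+O(1).
\end{equation}

For the second term, choose $\rho$ at random, with $\PP(\rho\mid Z)$ proportional to $F_\rho(Z)$. Let $\sD_\rho^*$ and $\sD_\rho$ refer to the law of $Z$ given $\rho$. Then $\EE\,\sD^*_\rho=\sD^*+I$, where $I\geq0$ is the mutual information of $Z$ and $\rho$. We have the identity
\[
\log\sum_{\rho'}F_{\rho'}=\log\frac{F_\rho}{\|F_\rho\|_s}+\log\frac{\|F_\rho\|_s}{\PP(\rho)}-\log\frac{\PP(\rho\mid Z)}{\PP(\rho)}.
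\]
By Lemma \ref{gfacts}, $F_\rho$ is invariant under $\Gamma=B_{m,m}(\xi_\rho)$, where $\xi_\rho\in\rho$. On taking expectations, we bound the first term by \eqref{gibbs}, and the second by Jensen's inequality and \eqref{rescale}. The third contributes $-I$. As $s\geq1$, the result is
\begin{equation}\label{coupling}
s\,\EE\log\sum_\rho F_\rho-\sD^*\leq\log\cM(n-m)-\EE\,\sD_\rho(\Gamma).
\end{equation}

To bound $\EE\,\sD_\rho(\Gamma)$ from below, we use \eqref{chain} along the chain
\[
\Gamma\cap B_0\subset\Gamma\cap C_0\subset\Gamma\cap B_1\subset\dots\subset\Gamma\cap B_{kM}\subset\Gamma.
\]
For $w<M$ we have $C_w\subset\Gamma$. Since conditioning on $\rho$ cannot increase entropy, the step from $B_w$ to $C_w$ contributes at least $\EE u_w$.

Now consider the step from $\Gamma\cap C_w$ to $\Gamma\cap B_{w+1}$, for any $w<kM$. In the coordinates at $\xi_\rho$, we see that its index $N_w$ does not depend on $\rho$. It contains a factor $Q$ for each $i\in\{2,\dots,k\}$ with $(w+1)R+(i-1)j\leq im$. The coset $Z+(\Gamma\cap B_{w+1})$ determines $Z+B_{w+1}$, and together with $Z+C_w$ it determines $Z+(\Gamma\cap C_w)$. Given $Z+B_{w+1}$, the conditional entropy of this step is therefore at most $\min\{v_w,\log N_w\}$. So the step contributes at least $\pi_w\log N_w-\sigma$. Altogether,
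\begin{equation}\label{cost}
\EE\,\sD_\rho(\Gamma)\geq\sum_{w<M}\EE u_w+\sum_{i=2}^k\Pi(iM)\log Q-kM\sigma-O(1).
\end{equation}

We insert \eqref{gain}, \eqref{coupling} and \eqref{cost} into \eqref{split}. The terms $\EE u_w$ cancel. Using \eqref{goodM}, and the bound $(\theta(s')-\Delta)\Pi(M)\leq\lambda_0M$, we arrive at
\begin{align*}
\log_p\mathcal I_\Xi&\leq(\lambda+\eta)(n-m)+(\lambda_0+3\epsilon)m+\eta n+O(1)\\
&\leq(\lambda+2\eta)n-\epsilon m+O(1).
\end{align*}
As $\epsilon m\geq4\eta n-O(1)$, this is the required estimate.
\end{proof}

\section{Proof of Theorem \ref{mainthm}(i)}\label{pfi}
By H\"older's inequality, we may assume that $2\leq s<s^*$. We write $[f]=\|f\|_{2s}^2$, take $q$ from Lemma \ref{highlow}, and put
\[
\beta=1-s/s^*,\qquad\zeta=\beta(1-1/q).
\]
Lemma \ref{refined} with $s'=s^*$, combined with H\"older's inequality, shows that for every $\eta>0$,
\begin{equation}\label{interp}
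[f]\ll_\eta p^{\eta n}\bigg(\sum_{\omega\text{ of level }n}[f_\omega]\bigg)^{1-\beta}\|g_n\|_s^\beta.
\end{equation}
By rescaling, the same holds for a sum supported on a class of level $j$, split into its subclasses of level $j+n$.

As before, $Q=p^R$. An \emph{$R$-class} is a class whose level is a multiple of $R$. Our first lemma gives a saving where there is heavy branching.

\begin{lemma}\label{heavy}
Let $f$ be supported on $n$ disjoint $R$-classes $\omega$ of positive level. Suppose that, for some integer $z$, each $\omega$ of level $wR$ is contained in $z+p^{(w-1)R}\ZZ$. Then for every $\eta>0$, uniformly in $R$,
\[
[f]\ll_\eta Q^\eta n^{1-\zeta}\Lambda,\qquad\text{where}\quad\Lambda=\max_\omega[f_\omega]+\|f\|_2^2.
\]
\end{lemma}
\begin{proof}
If $z\in\omega$, put $\rho=\omega$. Otherwise, let $\rho$ be the class adjacent to $z$ which contains $\omega$. The distinct classes $\rho$ are disjoint. The $n_\rho$ classes $\omega$ inside a given $\rho$ have a common level, which exceeds that of $\rho$ by less than $R$. By \eqref{interp} and \eqref{Sbound},
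\[
[f_\rho]\ll_\eta Q^\eta(n_\rho\Lambda)^{1-\beta}(n_\rho^{1/q}\Lambda)^\beta=Q^\eta n_\rho^{1-\zeta}\Lambda.
\]
Now apply both parts of Lemma \ref{highlow} to the classes $\rho$. Since $q(1-\zeta)\geq1$, we have $\sum_\rho n_\rho^{q(1-\zeta)}\leq n^{q(1-\zeta)}$, and the lemma follows.
\end{proof}

The second lemma handles light branching. It is essential that the bound does not depend on the levels of the classes.

\begin{lemma}\label{light}
For each $\epsilon>0$ there is $\epsilon_0>0$ such that the following holds for all large $R$, with $K=Q^{\epsilon_0}$. Consider a tree of $R$-classes with at most $N$ leaves and depth at most $\log N$, in which each vertex has at most $K$ children. If $f$ is supported on the leaves $\omega$, and $S=\sum_\omega|f_\omega|^2$, then
\[
[f]\ll_RN^\epsilon\|S\|_s.
\]
\end{lemma}
\begin{proof}
We may fix $\alpha_3,\dots,\alpha_k$ and absorb them into the weights. So assume that $k=2$, and take $L=1$. Put $\nu=s+2/\epsilon$ and $\epsilon_0=1/(3\nu)$. Suppose that $\log Q\geq2\sigma$, and let $\ell$ be large in terms of $R$.

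For a vertex $\tau$, let $G_{\tau,w}$ be the sum of $f_\omega\overline{f_{\omega'}}$ over the ordered pairs of distinct leaves in $\tau$ which lie in a common class of level $wR$. Equivalently,
\[
G_{\tau,w}=g_{\tau,wR}-\sum_{\omega\subset\tau}g_{\omega,wR}.
\]
This function is real, it vanishes for large $w$, and its mean over $H_{(w+1)R}$ is $G_{\tau,w+1}$. Let $S_{\tau,w}$ be the sum of $|f_\omega|^2$ over the leaves $\omega\subset\tau$ of level at least $(w+1)R$.

A class $\rho$ of level $wR$ has at most $K$ subclasses of level $(w+1)R$ which contain leaves. Indeed, if it has more than one, consider the deepest vertex containing $\rho$. Each child of this vertex which meets $\rho$ lies in a single such subclass. Cauchy's inequality now gives
\begin{equation}\label{jump}
0\leq G_{\tau,w}+S_{\tau,w}\leq K(G_{\tau,w+1}+S_{\tau,w}).
\end{equation}

Let $\Xi$ be a branching family of vertices, of height $\ell$, and put $G^*=\max_{\tau\in\Xi}\max_wG_{\tau,w}$. For $y>0$ and $T>2K^2$, consider the sets
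\[
U=\Big\{\min_{\tau\in\Xi}|f_\tau|^2>Ty,\ S<y\Big\},\qquad\Omega=\{G^*>y\}.
\]
Writing $|U|$ for Haar measure, we claim the good-$\lambda$ inequality
\begin{equation}\label{goodlambda}
|U|\leq N(2K^2/T)^\nu|\Omega|.
\end{equation}

We may suppose that $|U|>0$. On $U$ we have $G_{\tau,0}>y$ for every $\tau\in\Xi$. At a point of $U$, let $W$ be the largest $w$ for which $G_{\tau,w}>y$ for some $\tau\in\Xi$. The grouping of the leaves into classes must then change between levels $WR$ and $(W+1)R$, so $W$ takes at most $N$ values. Choose $U'\subset U$ with $|U'|\geq|U|/N$ on which $W$ is constant. Let $Z$ be uniformly distributed on $U'$, and put $\mathcal L=\log(|\Omega|/|U'|)$.

By \eqref{jump}, at every point of $U$ we have $G_{\tau,w}+y\leq K(G_{\tau,w+1}+y)$, while $G_{\tau,0}+y>Ty$. As $T>2K^2$, this forces $W\geq2$. Since $U'+H_{WR}\subset\Omega$, applying \eqref{gibbs} to the indicator function of $U'+H_{WR}$ gives $\sD(H_{WR})\leq\mathcal L$. Lemma \ref{dichotomy} therefore provides $\tau\in\Xi$, $\xi$ and $j$ with
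\begin{equation}\label{smallE}
\sum_{w<W-1}E_w(\xi,j)\leq\epsilon_0\mathcal L.
\end{equation}

We fix these, and drop $\tau$ from the notation. By Lemma \ref{gfacts}, $G_w$ is $B_w$-invariant and $S_w$ is $B_{w+1}$-invariant. The set $\Omega_w=\{\max_{w'\geq w}G_{w'}>y\}$ is thus $B_w$-invariant. On $\Omega_0$, let $w^*$ be the largest $w$ with $G_w>y$. Define
\[
h_w=\frac{G_w+y}{G_{w+1}+y}\quad\text{on }\Omega_{w+2}\cap\{S_w<y\},\qquad h_w=1\quad\text{elsewhere}.
\]
Then $h_w$ is $B_w$-invariant and has mean $1$ on each coset of $H_{(w+1)R}$. Also $0<h_w\leq K$, by \eqref{jump}. On $U'$ we have $2\leq w^*\leq W$, and
\[
\prod_{w<W-1}h_w=\frac{G_0+y}{G_{w^*-1}+y}\geq\frac{Ty}{K^2(G_{w^*+1}+y)}\geq\frac T{2K^2}.
\]
We use the bound $h_w\leq K$ on $\mathcal R_{w+1}$, and \eqref{localgibbs} on its complement. Together with \eqref{smallE}, this gives
\begin{equation}\label{Tbound}
\log\frac T{2K^2}\leq\epsilon_0\mathcal L+(\log K)\sum_{w\geq0}\PP(\Omega_{w+1}\cap\mathcal R_w).
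\end{equation}

Write $\varphi_w=\varphi_{B_w}$. Given $Z+B_{w+1}$, the mean of $\log(\varphi_w/\varphi_{w+1})$ is at least $\log Q-v_w$. This is always non-negative, and it is at least $\frac12\log Q$ on $\mathcal R_w$. Hence
\[
\tfrac12(\log Q)\sum_{w\geq0}\PP(\Omega_{w+1}\cap\mathcal R_w)\leq\sum_{w\geq0}\EE\Big(\bm1_{\Omega_{w+1}}\log\frac{\varphi_w}{\varphi_{w+1}}\Big)=\EE\log\frac{\varphi_0}{\varphi_{w^*}}.
\]
The set on which $w^*=w$ is $B_w$-invariant, so $\EE(1/\varphi_{w^*})\leq|\Omega_0|\leq|\Omega|$. Moreover $\varphi_0\leq1/|U'|$. By Jensen's inequality, the right-hand side is at most $\mathcal L$. Now \eqref{Tbound} gives $\log(T/2K^2)\leq3\epsilon_0\mathcal L=\mathcal L/\nu$, which proves \eqref{goodlambda}.

Since $G_{\tau,w}\leq g_{\tau,wR}$, Doob's maximal inequality shows that $\|G^*\|_s\ll_R[f]$. Integrating \eqref{goodlambda} against $y^{s-1}\,dy$, we deduce that
\[
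\oint\min_{\tau\in\Xi}|f_\tau|^{2s}\ll_RT^s\|S\|_s^s+NT^{-2/\epsilon}[f]^s.
\]
Choose $J$ with $2\big(2(KJ+1)^\ell\big)^{2s}\leq e^{\epsilon J/2}$, and apply Lemma \ref{broad} to the tree truncated at depth $J$. Only $O_R(1)$ families $\Xi$ occur. If $T$ is a large constant multiple of $N^{\epsilon/2}$, the terms involving $[f]^s$ can be absorbed on the left. We are left with
\[
[f]^s\leq e^{\epsilon J/2}\sum_\tau[f_\tau]^s+O_R\big(N^{s\epsilon/2}\|S\|_s^s\big),
\]
where $\tau$ runs over the leaves of the truncated tree. The same inequality applies to the subtree below each $\tau$, and $\sum_\tau\|\sum_{\omega\subset\tau}|f_\omega|^2\|_s^s\leq\|S\|_s^s$. After $\lceil J^{-1}\log N\rceil$ iterations we reach the leaves, and obtain $[f]^s\ll_RN^{s\epsilon}\|S\|_s^s$.
\end{proof}

Combining the two lemmas, we obtain a saving for an arbitrary family of classes, at the expense of a term involving only the $L^2$ norm.

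\begin{lemma}\label{saving}
There are $\gamma_0<1$ and $C>0$ such that, whenever $f$ is supported on at most $N$ disjoint classes $\omega$,
\[
[f]\leq CN^{\gamma_0}\max_\omega[f_\omega]+O_N(\|f\|_2^2).
\]
\end{lemma}
\begin{proof}
Let $\mathcal K(N)$ be the infimum of the numbers which can stand in place of $CN^{\gamma_0}$. Then $\mathcal K(N)\leq N^2$. We must show that
\[
\gamma=\limsup_{N\to\infty}\frac{\log\mathcal K(N)}{\log N}
\]
is less than $1$, so suppose that $\gamma\geq1$. Put $\epsilon=(1-1/q)/8$ and $\eta=\zeta\epsilon/8$, and choose an integer $b\geq3$ with $b^\eta\geq4$. Take $\epsilon_0$ from Lemma \ref{light}. Let $R$ be large in terms of all these quantities, and put $K=Q^{\epsilon_0}$.

Any class splits into at most $Q$ disjoint $R$-classes, and this does not increase $\max[f_\omega]$. In bounding $\gamma$, it is therefore enough to treat a family of $N$ disjoint $R$-classes, with $N$ large. We call them the members.

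If an $R$-class contains exactly $n\geq1$ members, we say that its \emph{type} is $\lceil\log_bn\rceil$. We build a tree with root $\ZZ$ as follows. The children of a vertex $\tau$ of positive type are the maximal $R$-classes in $\tau$ of smaller type. Each leaf has type $0$ and contains a single member.

Along the path to a leaf, the types form a sequence $m_0>m_1>\dots>0$, where $m_0=\lceil\log_bN\rceil\leq\log N$. There are at most $2^{m_0}$ such sequences. By the triangle inequality, at the cost of a factor $4^{m_0}\ll N^\eta$ in $[f]$, we may retain only the paths having one given sequence. A vertex of type $m$ has at most $b^{m-m'+1}$ descendants of type $m'$. Call the $i$-th step \emph{long} if its drop $a=m_{i-1}-m_i$ satisfies $b^{a+1}>K$, and \emph{short} otherwise. Let $\Sigma$ be the sum of the drops at the long steps.

Suppose first that $\Sigma\leq\epsilon m_0$. Number the children of each vertex, and sort the leaves according to the numbers met at the long steps. This splits $f$ into at most $b^{2\Sigma}\ll N^{2\epsilon}$ parts. Each part is supported on the leaves of a tree to which Lemma \ref{light} applies. By that lemma and \eqref{Sbound},
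\begin{equation}\label{case1}
[f]\ll_RN^{5\epsilon}\Big(N^{1/q}\max_\omega[f_\omega]+\|f\|_2^2\Big).
\end{equation}

Suppose instead that $\Sigma>\epsilon m_0$. We descend the tree in stages, each of which is either a long step or a maximal run of short steps. Say that a stage \emph{costs} $x$ if, for each vertex $\tau$ at its start,
\[
[f_\tau]\leq x\max_{\tau'}[f_{\tau'}]+O_{N,R}(\|f\|_2^2),
\]
where $\tau'$ runs over the descendants of $\tau$ at its end. By the definition of $\gamma$, a run of short steps with total drop $a$ costs $C_1b^{(\gamma+\eta)a}$, where $C_1\geq1$ is independent of $R$.

Consider a long step with drop $a$, starting at $\tau$. Among the $R$-classes in $\tau$ of the same type as $\tau$, the minimal ones are disjoint, so there are at most $b$ of them. Pick an integer $z$ in each. If a child of $\tau$ has level $wR$, then the class of level $(w-1)R$ containing it has the same type as $\tau$, and so contains one of these integers. The children thus fall into at most $b$ families to which Lemma \ref{heavy} applies. We use that lemma with exponent $\zeta\epsilon_0/4$, noting that
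\[
Q^{\zeta\epsilon_0/4}=K^{\zeta/4}\leq b^{\zeta(a+1)/4}.
\]
After enlarging $C_1$, still independently of $R$, we find that the step costs $C_1b^{(1-3\zeta/4)a}$.

As $R$ is large, every long step has $C_1^2\leq b^{\zeta a/4}$. The number of runs exceeds the number of long steps by at most one. Since $\gamma\geq1$, the product of all the costs is at most
\begin{equation}\label{case2}
C_1b^{(\gamma+\eta)(m_0-\Sigma)}b^{(1-\zeta/2)\Sigma}\leq C_1b^{(\gamma+\eta)m_0-\zeta\Sigma/2}\ll N^{\gamma-3\eta}.
\end{equation}
Restoring the factor $N^\eta$ in \eqref{case1} and \eqref{case2}, we conclude that $\gamma\leq\max\{1-2\epsilon,\gamma-2\eta\}$. This is a contradiction.
\end{proof}

We can now complete the proof. Put $\mathfrak D=\fJ_{s,k}(X)^{1/s}$, which is finite. Let $f$ have weights supported on $\cE(X)$, with $\|f\|_2=1$ and $[f]=\mathfrak D$. Call $\|f_\omega\|_2^2$ the \emph{mass} of the class $\omega$, and note that $[f_\omega]\leq\mathfrak D\|f_\omega\|_2^2$. Let $2\leq M<M'$ be powers of $2$.

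The terms with $|\fa_x|^2>1/M$ contribute at most $M^{1/2}$ to $\|f\|_{2s}$. Every other term lies in a maximal class $\omega$ of mass at most $1/M$, and these classes are disjoint. For $M\leq2^i<M'$, at most $2^{i+1}$ of them have mass in $(2^{-i-1},2^{-i}]$. By Lemma \ref{saving}, the part $f^{(i)}$ of $f$ supported on these satisfies
\[
[f^{(i)}]\leq2C\,2^{-i(1-\gamma_0)}\mathfrak D+O_{M'}(1).
\]

There remain the classes $\omega$ of mass at most $1/M'$. Each lies in a class, of level one less, whose mass exceeds $1/M$. At most $M$ of these larger classes are minimal under inclusion, and we pick an integer $z$ in each minimal one. Then every remaining $\omega$ contains, or is adjacent to, one of these integers. The rest of $f$ thus splits into at most $M$ parts $f'$, and Lemma \ref{highlow} gives
\[
[f']\ll1+\mathfrak D\Big(\sum_\omega\|f_\omega\|_2^{2q}\Big)^{1/q}\leq1+(M')^{-(1-1/q)}\mathfrak D.
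\]

Adding up the $L^{2s}$ norms of all the parts, we obtain
\[
\mathfrak D^{1/2}\leq C_2\Big(M^{-(1-\gamma_0)/2}+M(M')^{-(1-1/q)/2}\Big)\mathfrak D^{1/2}+O_{M'}(1),
\]
where $C_2$ is independent of $M$, $M'$ and $X$. Choose first $M$, and then $M'$, so large that the coefficient of $\mathfrak D^{1/2}$ on the right is at most $1/2$. Then $\mathfrak D\ll1$, and Theorem \ref{mainthm} is proved. \qed

\end{document}
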